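# The sharp Dirac–Sobolev inequality in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frank and Loss asked for the best constant in the conformally invariant inequality $\|D\psi\|_{2d/(d+1)}\ge C\|\psi\|_{2d/(d-1)}$ for the Dirac operator on $\mathbb R^d$. The answer was known only for $d\le4$. We determine the constant and all optimizers for every $d\ge5$. As consequences we obtain sharp div–curl and gradient–Laplacian inequalities.

## 1. Introduction

Let $e_1,\dots,e_d$ be skew-Hermitian matrices on $\Sigma=\mathbb C^{2^{\lfloor d/2\rfloor}}$ with $e_je_k+e_ke_j=-2\delta_{jk}$. Put $D=\sum_j e_j\partial_j$ and
$$p=\frac{2d}{d+1},\qquad q=\frac{2d}{d-1}.$$
In their work on magnetic zero modes, Frank and Loss [FL1, FL2, FL3] posed the problem of finding the best constant in $\|D\psi\|_p\ge C\|\psi\|_q$. They conjectured that Killing spinors are optimal. The following is known.

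* Wang and Zhang [WZ1] showed that Killing spinors are unstable, which disproves that conjecture.
* Bieganowski and Mederski [BM] showed that
$$\psi_*(z)=(1+|z|^q)^{-(d-1)/2}\psi_0,\qquad \psi_0\in\Sigma\setminus\{0\},$$
has a smaller quotient than the Killing spinors. This quotient is the Aubin–Talenti constant of the scalar embedding $\dot W^{1,p}\subset L^q$, namely
$$K_d=\frac d2\left(\frac{2|\mathbb S^d|}{d}\,\frac{\Gamma(\frac{d+1}2)^2}{\Gamma(\frac d2)^2}\right)^{1/d}.$$
* Seo [S] proved that $K_d$ is the best constant for $d=2,3,4$ and classified the optimizers there. The case $d\ge5$ is left open in [S].

We settle all remaining dimensions.

**Theorem 1.** *Let $d\ge5$. If $\psi\in L^q(\mathbb R^d;\Sigma)$ and $D\psi\in L^p$, then*
$$\|D\psi\|_p\ge K_d\|\psi\|_q .$$
*A nonzero $\psi$ gives equality if and only if it is the image of some $\psi_*$ under a Möbius transformation, acting on spinors with conformal weight $(d-1)/2$.*

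**Corollary 2.** *Let $d\ge5$. Every $k$-form $\beta\in L^q(\mathbb R^d)$ satisfies*
$$K_d\|\beta\|_q\le\big\|(|\mathrm d\beta|^2+|\mathrm d^*\beta|^2)^{1/2}\big\|_p ,$$
*and the constant is sharp for $k\in\{0,1,d-1,d\}$. In particular $K_d\|\nabla v\|_q\le\|\Delta v\|_p$ whenever $\nabla v\in L^q$, and this is sharp as well.*

### Method

We use the strategy of Wang and Zhang's sharp criterion for zero modes [WZ2]. One splits the derivative of the normalized spinor into a part forced by the equation and a Clifford-trace-free remainder $S$. The remainder is kept, and is exploited through further identities for tensors built from the spinor. The terms that are not conformally invariant are paid for by balancing the solution and applying an improved Sobolev inequality.

The conformal metric, and the idea of comparing mass and volume by a divergence identity, come from [S]. The resulting quadratic form loses positivity in two ways as $d$ grows. Proposition 9 repairs the first by a Hardy-type inequality in terms of $S$. Proposition 10 repairs the second by a Kazdan–Warner identity and balancing.

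### Results used

Throughout, $dy$ is the uniform probability measure on the round sphere $(\mathbb S^d,g_0)$, and $2^*=2d/(d-2)$.

**(A)** [S, Proposition 2.2 and Lemma 2.3]. For every $d\ge2$ the infimum of $\|D\psi\|_p/\|\psi\|_q$ is attained. A positive multiple of any minimizer is the first component of an $L^q$ solution of
$$D\psi=\tfrac d2|\chi|^{q-2}\chi,\qquad D\chi=\tfrac d2|\psi|^{q-2}\psi. \tag{1}$$
Every $L^q$ solution of (1) has $\|\psi\|_q=\|\chi\|_q$.

**(B)** (Aubin, Talenti.) For $u\in H^1(\mathbb S^d)$,
$$\|u\|_{2^*}^2\le\int u^2dy+\frac4{d(d-2)}\int|\nabla u|^2dy.$$
Equality holds only for conformal images of constants.

**(C)** If in addition $\int y|u|^{2^*}dy=0$, then
$$\|u\|_{2^*}^2\le\int u^2dy+2^{-2/d}\frac4{d(d-2)}\int|\nabla u|^2dy .$$
A weaker form of (C) was proved in [WZ2], where (C) was conjectured. It is proved in [SA]; see also [SM]. We use (C) only for $d\ge11$.

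## 2. Reduction to an energy gap

From now on $d\ge5$, $r=d/(d-1)$ and $c_d=d(d-1)/4$. For $x\in[-1,1]$ put
$$a=\frac{1-x}2,\quad b=\frac{1+x}2,\quad \sigma=1-x^2,\quad s=\sqrt\sigma,\quad w=(a^r+b^r)^{1-d},\quad \Lambda=-\frac{w'}w .$$
The function $w$ is even and $1\le w\le2$. By stereographic projection,
$$\bar w:=\int w(y_{d+1})\,dy=\frac{2^d}{|\mathbb S^d|}\int_{\mathbb R^d}(1+|z|^q)^{1-d}dz=\frac4d\,\frac{\Gamma(\frac{d+1}2)^2}{\Gamma(\frac d2)^2}.$$

For a solution of (1) define
$$I=\frac{\|\psi\|_q^q+\|\chi\|_q^q}{\bar w\,|\mathbb S^d|}.$$
Since $\|\psi\|_q=\|\chi\|_q$, we have $\|D\psi\|_p/\|\psi\|_q=K_dI^{1/d}$. The quotient of $\psi_*$ is $K_d$. So, by (A) and conformal invariance, Theorem 1 follows from the next statement, which does not assume minimality.

**Theorem 3.** *Let $(\psi,\chi)$ be a nonzero $L^q$ solution of (1) with $I\le1$. Then $I=1$ and $\psi$ is a Möbius image of some $\psi_*$.*

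Fix such a solution and transfer it conformally to $\mathbb S^d$. The point at infinity is removable because $q>d/(d-1)$.

On the sum of two copies of the spinor bundle, use the real inner product and define
$$X\cdot(\psi,\chi)=(X\cdot\chi,X\cdot\psi),\qquad \omega(\psi,\chi)=(-\psi,\chi).$$
This Clifford multiplication is skew and anticommutes with the parallel symmetric involution $\omega$. We denote it by juxtaposition and write $D$ for its Dirac operator. Indices $\pm$ denote components in the eigenbundles of $\omega$. For $\Psi=(\psi,\chi)$, system (1) becomes
$$D\Psi=\tfrac d2\big(|\Psi_-|^{q-2}\Psi_-+|\Psi_+|^{q-2}\Psi_+\big). \tag{2}$$

Let $\nabla^0$ be the round spin connection. The metric connection $\nabla^K_X=\nabla^0_X+\frac12X$ is flat, so the bundle is trivialized by its parallel sections, the Killing spinors.

**Lemma 4.** *We have $\Psi\in C^2(\mathbb S^d)$. On $\Omega=\{\Psi\ne0\}$,*
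$$\int_\Omega|\Psi|^{2-q}|\nabla^0\Psi|^2dy<\infty.$$

*Proof.* Write (2) as $D\Psi=P\Psi+f$, where $P$ is the potential restricted to $\{|\Psi|>L\}$ and $f$ is bounded. Then $\|P\|_d\to0$ as $L\to\infty$. Given finite $n\ge q$, the operator $D^{-1}P$ is a contraction on both $L^q$ and $L^n$ for large $L$. Hence $\Psi\in L^n$. The nonlinearity has a Hölder continuous derivative, so $L^n$ and Schauder estimates give $\Psi\in C^2$.

Put $\nu=q-2<1$. For each real component $v$ of $\Psi$ in the Killing trivialization, integration by parts gives
$$(1-\nu)\int(v^2+\varepsilon^2)^{-\nu/2}|\nabla v|^2\le\int|v|^{1-\nu}|\Delta v|.$$
Now use $|v|\le|\Psi|$ and let $\varepsilon\to0$. ∎

On $\Omega$ define
$$\phi=\frac\Psi{|\Psi|},\qquad x=\langle\omega\phi,\phi\rangle,\qquad \rho=\frac{|\Psi_-|^q+|\Psi_+|^q}{|\Psi|^2},\qquad u=\rho^{(d-2)/2},$$
and extend $\rho$ and $u$ by zero. Then $|\phi_-|^2=a$, $|\phi_+|^2=b$ and $|\Psi|^2=w\rho^{d-1}$.

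After a Möbius transformation (Hersch's lemma) we may assume $\int y\rho^d\,dy=0$. Write
$$[f]=\int_\Omega f\rho^d\,dy,\qquad V=[1],\qquad B=\int u^2dy,\qquad G=\frac{d-1}{d-2}\int|\nabla^0u|^2dy .$$
Then $[w]=\bar wI$. In particular $V\le2I\le2$.

From now on, unmarked $\nabla$, $\operatorname{div}$ and $D$ refer to the $C^2$ metric $g=\rho^2g_0$ on $\Omega$. Vectors are identified with their components in corresponding orthonormal frames of $g_0$ and $g$.

Let $\theta_\varepsilon=\theta(|\Psi|/\varepsilon)$, where $\theta$ is smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The function $u^2$ is comparable to $|\Psi|^{4-q}$, so Lemma 4 gives
$$[|\nabla\phi|^2]<\infty,\qquad [|\nabla\theta_\varepsilon|^2]\to0.$$
It also gives $\theta_\varepsilon u\to u$ and $\theta_\varepsilon u\phi\to u\phi$ in $H^1(\mathbb S^d)$. Consequently $[\operatorname{div}W]=0$ for every $C^1$ field $W$ on $\Omega$ with $[|W|^2+|\operatorname{div}W|]<\infty$. This covers every divergence integrated on $\Omega$ below.

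By (B) and (C) respectively, the Sobolev deficit
$$\mathcal E=G+c_dB-c_dV^{1-2/d}$$
satisfies
$$\mathcal E\ge0,\qquad \mathcal E\ge(1-2^{-2/d})G. \tag{3}$$

## 3. The decomposition and its identities

The spinors $\phi,e_1\phi,\dots,e_d\phi$ are orthonormal. Put $J_j=\langle e_j\omega\phi,\phi\rangle$. Then
$$\omega\phi=x\phi-J\phi+\zeta,\qquad \zeta\perp\phi,\ e_j\phi,\qquad Z:=|\zeta|^2=\sigma-|J|^2 .$$
Define
$$F=\nabla x-J,\qquad S_j=\nabla_j\phi+\tfrac1de_jD\phi,\qquad N=b|S_-|^2-a|S_+|^2 .$$
For a vector $X$ we write $S_X=\sum_j X_jS_j$.

Let
$$n_-=\frac{a^{r-1}}{a^r+b^r},\qquad n_+=\frac{b^{r-1}}{a^r+b^r}.$$
Then $an_-+bn_+=1$ and $n_+-n_-=2\Lambda/d$. By conformal covariance, $\sqrt w\,\phi$ solves (2) in the metric $g$. With $Y=\frac\Lambda d\nabla x$, this says
$$D\phi=\tfrac d2(n_-\phi_-+n_+\phi_++Y\phi)=\tfrac d2\phi+\tfrac\Lambda2(F\phi+\zeta). \tag{4}$$
Therefore
$$\nabla_j\phi=-\tfrac12e_j\phi-\tfrac\Lambda{2d}e_j(F\phi+\zeta)+S_j. \tag{5}$$

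Pair (5) with $\phi$ and with $\omega\phi$, using $\langle e_jF\phi,\omega\phi\rangle=-xF_j$ and $\langle e_j\zeta,\omega\phi\rangle=0$. The result is
$$\langle S_j,\phi_\pm\rangle=\pm\tfrac14n_\mp F_j,\qquad \langle S_j,(\omega-x)\phi\rangle=\tfrac12F_j. \tag{6}$$

Since $\sum_j e_jS_j=0$, every spinor $\Xi$ satisfies
$$\langle S_X,\Xi\rangle=\sum_j\big\langle S_j,\,X_j\Xi+\tfrac1de_jX\Xi\big\rangle.$$
This is the projection argument of [WZ2]. Together with Cauchy–Schwarz and (6) it gives
$$|S_X|^2\le\frac{|X|^2|S|^2}r,\qquad |F|^2\le\frac{4\sigma}r|S|^2. \tag{7}$$

**Lemma 5.** *On $\Omega$,*
$$\operatorname{div}J=-d\,x+\Lambda(F\cdot J-Z), \tag{8}$$
$$\operatorname{div}F=\Lambda\,\nabla x\cdot F-4N, \tag{9}$$
$$\nabla_JZ=\tfrac{2\Lambda}d|J|^2Z-4\langle S_J,(x+J)\zeta\rangle. \tag{10}$$
*Moreover,*
$$G+\Big[|S|^2-\frac{\Lambda^2}{4r}(|F|^2+Z)\Big]=c_d(V-B). \tag{11}$$

*Proof.* Identity (8) follows from $\operatorname{div}J=-2\langle D\phi,\omega\phi\rangle$ and (4).

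For (9), work first on $\{ab>0\}$, where everything is smooth. Let $R$ be the scalar curvature of $g$. The Lichnerowicz formula gives
$$\operatorname{div}\langle S,\phi_\pm\rangle=|S_\pm|^2+\tfrac R4|\phi_\pm|^2-\tfrac1r\langle D^2\phi_\pm,\phi_\pm\rangle. \tag{12}$$
By (4), $D\phi_\pm=\frac d2(n_\mp\phi_\mp+Y\phi_\pm)$. Since $Y$ is a gradient,
$$D(Y\Xi)=-(\operatorname{div}Y)\Xi-2\nabla_Y\Xi-YD\Xi.$$
Also $\langle e_j\phi_+,\phi_-\rangle=J_j/2$. Hence
$$\tfrac2d\langle D^2\phi_\pm,\phi_\pm\rangle=\Big(\tfrac d2(n_+n_-+|Y|^2)-\operatorname{div}Y\Big)|\phi_\pm|^2\mp\tfrac12\big(\nabla n_\mp\cdot J+Y\cdot\nabla x\big).$$
Take $a$ times $(12)_+$ minus $b$ times $(12)_-$. The multiples of $|\phi_\pm|^2$ cancel. Using (6) and $a\nabla n_-+b\nabla n_+=-Y$, we get
$$\tfrac14(\operatorname{div}F-Y\cdot F)=-N+\tfrac{d-1}4Y\cdot F.$$
This is (9). By (1), if one component of $\Psi$ vanishes on an open set, so does the other. Thus $\{ab>0\}$ is dense in $\Omega$, and (9) extends by continuity.

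For (10), note that $(x+J)\omega\phi=(1-Z)\phi+(x+J)\zeta$. Differentiating $Z=1-x^2-|J|^2$ therefore gives
$$\nabla_JZ=-4\langle\nabla_J\phi,(x+J)\zeta\rangle.$$
Insert (5). Both $J\phi$ and $JF\phi$ are orthogonal to $\zeta$ and to $J\zeta$. The only nonobvious case is $\langle JF\phi,\zeta\rangle=0$, which follows by expanding $\zeta=(\omega-x+J)\phi$. This proves (10).

Finally, apply the integrated Lichnerowicz formula to $\theta_\varepsilon\phi$. By conformal covariance of the Yamabe functional, $[\frac R4\theta_\varepsilon^2]\to G+c_dB$. In the limit,
$$G+c_dB+[|S|^2]=\tfrac1r[|D\phi|^2],$$
and (4) gives (11). ∎

## 4. Estimates in one variable

Let $0\le x=\tanh t<1$ and put $\lambda=\Lambda/r$. We use the elementary bounds
$$\sigma t^2\le0.44,\quad \sigma t\le0.45,\quad \sigma xt\le0.33,\quad st^2\le1.2\,x^2,\quad st\le x,\quad \sigma\le4e^{-2t}. \tag{13}$$
The maxima of $\sigma t^2$, $\sigma t$, $\sigma xt$ and $st^2/x^2$ are $0.439\ldots$, $0.447\ldots$, $0.319\ldots$ and $1.169\ldots$ respectively.

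Watson's inequality $\Gamma(z+1)^2>(z+\frac14)\Gamma(z+\frac12)^2$ [W], applied at $z=\frac{d-1}2$ and $z=\frac d2$, gives
$$2-\frac1d<\bar w<\frac{4d}{2d+1}. \tag{14}$$

**Lemma 6.** *We have*
$$2rc\,\sigma\le-w''\le\frac{2r}{\sigma^2},$$
*with $c=0.745$ for $d\ge5$ and $c=0.94$ for $d\ge11$. Moreover $0\le\lambda\le t$ and $\Lambda\le\max(t,1.2)$.*

*Proof.* We have $w=2\cosh^dt/\cosh^{d-1}(rt)$. With $\tau=\tanh(rt)$, differentiation gives
$$\Lambda=\frac{d(\tau-x)}\sigma,\qquad -w''=\frac{rw}{\sigma^2}\big(1-\tau^2-(d^2-1)(\tau-x)^2\big).$$
This proves the upper bound for $-w''$. It can also be written as
$$\frac{-w''}{2r\sigma}=\frac{\cosh^{d+4}t}{\cosh^{d+1}(rt)}\Big(\cosh^2t-(d^2-1)\sinh^2\frac t{d-1}\Big).$$

Taylor's formula gives
$$\log\cosh(rt)\le\log\cosh t+\frac{xt}{d-1}+\frac{\sigma t^2}{2(d-1)^2}.$$
Since $xt\le2\log\cosh t$ and $\frac{d+1}{d-1}\le\frac32$, the first factor is at least $\exp\big(-0.22\frac{d+1}{(d-1)^2}\big)$. This exceeds $0.92$ for $d\ge5$ and $0.973$ for $d\ge11$.

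The second factor increases with $d$. In its power series at $d=5$ and at $d=11$, only the coefficient of $t^2$ is negative. The two series are bounded below by
$$1-0.5t^2+0.3t^4+0.044t^6\ge0.81,\qquad 1-0.2t^2+0.329t^4\ge0.969,$$
respectively. This proves the lower bound for $-w''$.

With $T=\tanh\frac t{d-1}$, the addition formula gives
$$\Lambda=\frac{d\,T}{1+xT}\le\frac{d\,t}{d-1+xt}.$$
Hence $\lambda\le t$. For $t\ge1.2$ we have $xt\ge1$, so $\Lambda\le t$. Finally $\Lambda$ is increasing, because $\Lambda'=\Lambda^2-w''/w>0$. ∎

Define
$$\eta(x)=(d-1)\sigma^{-d/2}\int_x^1\Big(1-\frac{w(v)}{\bar w}\Big)(1-v^2)^{d/2-1}dv,\qquad h=\eta'+\Lambda\eta .$$
The function $\eta$ is odd, by the definition of $\bar w$. Rescaling the interval of integration to $[0,1]$ shows that $\eta\in C^1[-1,1]$. It solves
$$\sigma\eta'-d\,x\eta=(d-1)(w/\bar w-1). \tag{15}$$

We fix the following constants.

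| | $\eta_1$ | $\eta_2$ | $\vartheta$ |
|---|---|---|---|
| $5\le d\le10$ | $3/16$ | $1/8$ | $0.9$ |
| $d\ge11$ | $0.235$ | $0.19$ | $0.95$ |

Put also
$$\eta_*=\eta_1+\eta_2,\qquad m=\frac{3d-1}{2d^2},\qquad \bar\eta=\frac{1-m}2=\frac{2d-1}{4dr}.$$

**Lemma 7.** *On $[0,1]$,*
$$\eta'\ge\eta_1+\eta_2\sigma,\qquad \eta_*x\sqrt s\le\eta_*x-\tfrac13\eta_2x^3\le\eta\le\bar\eta,\qquad 0\le\sigma h\le0.781 .$$

*Proof.* Let $\mathcal M=-\sigma\partial_x^2+(d+4)x\partial_x+2(d+1)$. Differentiating (15) twice gives
$$\mathcal M\eta'=-\frac{d-1}{\bar w}\,w''.$$
Direct computation gives
$$\mathcal M\sigma^{-1}=2d\,\sigma^{-2},\qquad \mathcal M\Big(\frac{d+4}{d+1}+\sigma\Big)=4(d+3)\sigma .$$
If $f$ is bounded below on $(-1,1)$ and $\mathcal Mf\ge0$, then $f\ge0$, as one sees at an interior minimum of $f+\varepsilon/\sigma$. So Lemma 6 and (14) yield
$$\frac{c\,(d+\frac12)}{4(d+3)}\Big(\frac{d+4}{d+1}+\sigma\Big)\le\eta'\le\frac1{\bar w\sigma}.$$
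The quotient $\frac{(d+1/2)(d+4)}{(d+1)(d+3)}$ is at least $1$, and at least $1.02$ for $5\le d\le10$. The quotient $\frac{d+1/2}{d+3}$ increases with $d$. This gives the stated lower bound for $\eta'$.

The lower bounds for $\eta$ follow by integration and from $\sqrt s\le1-x^2/4$. By (15) and (14),
$$\eta\le\eta(1)=\frac{1-1/\bar w}r<\bar\eta.$$
Finally, $\sigma h\le1/\bar w+r\bar\eta\,\sigma t\le\frac59+0.225<0.781$. ∎

## 5. Three integral inequalities

### Mass against volume

Put
$$\ell=\frac\vartheta2h-\frac{\Lambda^2}{4r}.$$

**Proposition 8.** $\quad\mathcal E+\big[|S|^2-2\eta N+\ell(|F|^2+Z)\big]\le0.$

*Proof.* Integrate $\operatorname{div}(\eta J)$ and $\operatorname{div}(\eta F)$, using (8), (9), (15) and $\nabla x\cdot J=\sigma-Z+F\cdot J$. This gives
$$(d-1)(I-V)=[h(Z-F\cdot J)]=[h(|F|^2+Z)-4\eta N]. \tag{16}$$

Put $k=I/V\ge\frac12$. Since $I\le1$, we have $V^{-2/d}\ge k^{2/d}$. Adding half of (16) to (11) therefore gives
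$$\mathcal E+\Big[|S|^2-2\eta N+\Big(\frac h2-\frac{\Lambda^2}{4r}\Big)(|F|^2+Z)\Big]\le c_dV\Big(1+\frac2d(k-1)-k^{2/d}\Big). \tag{17}$$

The last parenthesis is at most $0.78\cdot\frac2d(1-\frac2d)(k-1)^2$. For $k\ge1$ this is Taylor's formula. For $\frac12\le k\le1$, compare second derivatives with those of $k-1-\log k$, which is at most $0.78(k-1)^2$ there.

By Cauchy–Schwarz, $(Z-F\cdot J)^2\le\sigma(|F|^2+Z)$. So the first equality in (16) and Lemma 7 give
$$(d-1)^2V(k-1)^2\le0.781\,[h(|F|^2+Z)].$$
The right side of (17) is thus at most
$$0.61\,\frac{d-2}{d(d-1)}\Big[\frac h2(|F|^2+Z)\Big].$$
In both ranges of $d$ we have $0.61\frac{d-2}{d(d-1)}\le1-\vartheta$. ∎

The coefficient $\ell$ is negative near $x=\pm1$. The next two propositions compensate for this in the $Z$ term and in the $F$ term.

### A Hardy inequality for $Z$

Since $Z\le s^2$, we may interpret $Z/s$ as $0$ where $s=0$.

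**Proposition 9.**
$$\Big[\Big(\frac{(d-1)x^2}s-1\Big)Z\Big]\le\Big[\sqrt{(2+16x^2)Z/r}\ |S|\Big].$$

*Proof.* The field $W=xZJ/s$ is $C^1$ on $\Omega$, because $|J|\le s$, $0\le Z\le s^2$, and locally $|\nabla Z|\le Cs$ and $|\nabla s|\le C$. Put $P=1+\sigma\Lambda x$. By (13), $1\le P\le\sqrt2$. Identities (6), (8) and (10) give
$$\operatorname{div}W=\frac{1-d\,x^2+\frac2d\Lambda x|J|^2}s\,Z-\frac{PZ^2}{s^3}+\langle S_J,\Xi\rangle,$$
where
$$\Xi=\frac{2PZ}{s^3}(\omega-x)\phi-\frac{4x}s(x+J)\zeta .$$

We have $\frac2d\Lambda x\sigma\le\frac12sx^2$ and $s+\frac12x^2\le1$. So the coefficient of $Z$ in the first term is at most $1-(d-1)x^2/s$.

Since $\langle(\omega-x)\phi,(x+J)\zeta\rangle=xZ$, the cross term in $|\Xi|^2$ is nonpositive. Using $4Z|J|^2\le\sigma^2$, we obtain
$$|J|^2|\Xi|^2\le|J|^2\Big(\frac{4P^2Z^2}{\sigma^2}+\frac{16x^2Z}\sigma\Big)\le(2+16x^2)Z .$$
Now apply (7) and integrate. ∎

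### The nonlocal inequality

**Proposition 10.** *If $d\ge11$, then*
$$\big[4wxN-w|F|^2-w^2|S|^2-\sigma Z\big]\le\frac{16.1}d\Big(G+\Big[|S|^2+\frac2d\cdot\frac{\Lambda^2}{4r}Z\Big]\Big).$$

*Proof.* Let $\Phi=u\phi$. Choose a unit Killing spinor $\Theta$ such that the mean of $\Phi$ in the Killing trivialization is a real multiple of $\Theta$. Define $\alpha\in[0,\pi]$ by $\cos\alpha=\langle\phi,\Theta\rangle$.

Put $x_0=\langle\omega\Theta,\Theta\rangle$ and $X_j=\langle e_j\omega\Theta,\Theta\rangle$. The Killing equation gives $\nabla^0x_0=X$ and $\nabla^0X=-x_0g_0$.

*Step 1: a Kazdan–Warner identity.* In the round metric let $T_{jk}=\langle e_j\nabla^0_k\Psi,\Psi\rangle$ and $H=\operatorname{tr}T$. By (2),
$$\sum_j\nabla^0_jT_{jk}=\langle\nabla^0_kD^0\Psi,\Psi\rangle-\langle\nabla^0_k\Psi,D^0\Psi\rangle=\Big(1-\frac2q\Big)\nabla^0_kH=\frac1d\nabla^0_kH .$$
The curvature term vanishes because it is a multiple of $\langle e_k\Psi,\Psi\rangle$.

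For $j\ne k$, equation (2) also gives $\langle e_je_kD^0\Psi,\Psi\rangle=0$. This says that $T_{jk}-T_{kj}$ is the divergence of the 3-form $\frac12\langle e_je_ke_l\Psi,\Psi\rangle$, so it is itself divergence free. Hence the trace-free symmetric part $Q$ of $T$ is divergence free. Integrating the round divergence of $x_0Q(X,\cdot)$ gives
$$\int Q(X,X)\,dy=0.$$

Multiplying a spinor by a real function multiplies $T$ by the square of that function. By conformal covariance, the round twistor derivative of $\rho^{-1/2}\phi$ is $\rho^{1/2}S$. So $Q$ is the symmetric part of $\rho^dw\langle e_jS_k,\phi\rangle$, and
$$\big[w\langle S_X,X\phi\rangle\big]=0. \tag{18}$$

*Step 2: the bound $|J\otimes J-X\otimes X|^2\le8\sin^2\alpha$.* The operators $\Gamma_j=e_j\omega$ are symmetric anticommuting involutions. Write
$$\phi=\cos\tfrac\alpha2\,f_1+\sin\tfrac\alpha2\,f_2,\qquad \Theta=\cos\tfrac\alpha2\,f_1-\sin\tfrac\alpha2\,f_2,$$
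with $f_1,f_2$ orthonormal. Put $L_j=\langle\Gamma_jf_1,f_2\rangle$ and $(M_i)_j=\langle\Gamma_jf_i,f_i\rangle$. Then
$$J\otimes J-X\otimes X=2\sin\alpha\,(L\otimes M+M\otimes L),$$
where $M$ is a convex combination of $M_1$ and $M_2$.

Bessel's inequality gives $(M_i\cdot v)^2+(L\cdot v)^2\le1$ for every unit vector $v$. Therefore
$$|L\otimes M_i+M_i\otimes L|^2=2|L|^2|M_i|^2+2(L\cdot M_i)^2\le2|M_i|^2(2-|M_i|^2)\le2,$$
and the bound follows by convexity.

*Step 3: reduction to a Poincaré inequality.* By (9), $\operatorname{div}(wF)=-4wN$. Test this with $x$. Then use (6), (18), Step 2 and the orthogonality of $\zeta$ to the $e_j\phi$:
$$\begin{aligned}
\big[4wxN-w|F|^2\big]&=[wF\cdot J]\\
&=2\big[w\big(\langle S_J,\zeta-J\phi\rangle+\langle S_X,X\phi\rangle\big)\big]\\
&\le2\big[w|S|(\sigma Z+8\sin^2\alpha)^{1/2}\big]\\
&\le\big[w^2|S|^2+\sigma Z+8\sin^2\alpha\big].
\end{aligned} \tag{19}$$
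The spinor $\Phi^\perp=\Phi-\langle\Phi,\Theta\rangle\Theta$ has mean zero and length $u\sin\alpha$. Hölder's inequality, (B), the Poincaré inequality on $\mathbb S^d$ and $V\le2$ give
$$[\sin^2\alpha]\le V^{2/d}\|\Phi^\perp\|_{2^*}^2\le2^{2/d}\frac{d+2}{d(d-2)}\int|\nabla^K\Phi|^2dy. \tag{20}$$

*Step 4: the energy of $\Phi$.* By conformal covariance,
$$D^0\Phi=u\rho\,D\phi-\frac1{d-2}(\nabla^0u)\phi.$$
The round Lichnerowicz formula and (4) give
$$\begin{aligned}
\int|\nabla^K\Phi|^2&=\int\Big(|D^0\Phi|^2-\langle D^0\Phi,\Phi\rangle-\tfrac{d(d-2)}4u^2\Big)\\
&=\frac{d^2}4(V-B)+\frac d2\Big(B-\int\rho^{d-1}\Big)+\frac14[\Lambda^2Z]+\int\Big|\frac{u\rho\Lambda F}2-\frac{\nabla^0u}{d-2}\Big|^2 .
\end{aligned} \tag{21}$$

Let $\rho_0=\min(1,V^{1/d})$ and $\Delta=(V^{1-2/d}-V)_+$. By convexity,
$$\rho^{d-1}\ge\rho_0\rho^{d-2}+\frac{\rho_0}{d-2}\big(\rho^{d-2}-\rho_0^{d-2}\big).$$
Integrate this, treating $V\ge1$ and $V<1$ separately and using $B\le V^{1-2/d}$. In both cases
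$$B-\int\rho^{d-1}\le\frac{V-B+(d-1)\Delta}{d-2}.$$
So the first two terms on the right of (21) are at most
$$\Big(1+\frac r{d-2}\Big)c_d(V-B)+\frac2{d-2}c_d\Delta.$$

By (7), (13) and $r\le1.1$, we have $\frac12|\Lambda F|\le0.7|S|$. Then (11) and $\mathcal E\ge0$ give $c_d\Delta\le[\frac{\Lambda^2}{4r}Z]$.

Now substitute (11) for $c_d(V-B)$. Since $1+\frac r{d-2}\ge r$, its negative part absorbs the term $\frac14[\Lambda^2(|F|^2+Z)]$ in (21). The cross term in the last square of (21) is at most $\frac{0.7}{d-2}(G+[|S|^2])$, and the remaining term is at most $G/(d-2)^2$. Since $r+0.7+\frac1{d-2}<2$, we conclude that
$$\int|\nabla^K\Phi|^2\le\frac d{d-2}\Big(G+\Big[|S|^2+\frac2d\cdot\frac{\Lambda^2}{4r}Z\Big]\Big).$$

Combine this with (19) and (20). The number $8\cdot2^{2/d}\,d(d+2)/(d-2)^2$ decreases with $d$ and is less than $16.1$ at $d=11$. ∎

## 6. Proof of Theorem 3

Set
$$(\xi,\delta,\kappa)=\begin{cases}(0,\,0,\,1),&5\le d\le10,\\ (0.08,\,m,\,1.022),&d\ge11,\end{cases}\qquad \gamma=\frac{0.3\,\kappa r}{d-1}.$$
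Add Proposition 8, $\gamma$ times Proposition 9, and, if $d\ge11$, $\xi$ times Proposition 10.

For $d\ge11$ we have
$$16.1\,\xi=1.288<1.3<d(1-2^{-2/d}),$$
so by (3) the deficit $\mathcal E$ absorbs the term in $G$. In the same range, $1.288/d\le m$ and $1+2.576/d^2\le\kappa$. In all cases we obtain
$$\Big[\mathcal A+\mathcal BZ-\gamma\sqrt{(2+16x^2)Z/r}\ |S|\Big]\le0, \tag{22}$$
where
$$\mathcal A=(1-\delta-\xi w^2)|S|^2-2(\eta-2\xi wx)N+(\ell-\xi w)|F|^2,$$
$$\mathcal B=\frac\vartheta2h+\frac{\kappa r}4\Big(\frac{1.2\,x^2}s-\lambda^2\Big)-\gamma-\xi\sigma .$$

We show that the integrand of (22) is positive unless $S=0$ and $Z=0$. It is symmetric under $x\mapsto-x$, $S_+\leftrightarrow S_-$, so we assume $x\ge0$.

### Lower bound for $\mathcal B$

By (13) we can write $\sqrt s\,\lambda=vx$ with $0\le v\le\sqrt{1.2}$. Lemma 7 gives $\Lambda\eta\ge r\eta_*x^2v$. By concavity in $v$,
$$\tfrac12\vartheta\eta_*v+\tfrac14(1.2-v^2)\ge\tfrac12\vartheta\eta_*.$$
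Since $\kappa/s\ge1$, it follows that
$$\mathcal B\ge\Big(\frac{\vartheta\eta_*}2-\gamma-\xi\Big)\sigma+\Big(\frac\vartheta2(\eta_1+r\eta_*)-\gamma\Big)x^2 .$$
For $5\le d\le10$ this is at least $0.046\,\sigma+0.166\,x^2$. For $d\ge11$ we have $\gamma\le0.034$, and it is at least $0.087\,\sigma+0.279\,x^2$.

Now $2+16x^2=2\sigma+18x^2$. Hence
$$\mathcal B\ge\frac{B_0}{18}(2+16x^2),$$
with $B_0=0.166$ and $B_0=0.279$ respectively. By the discriminant test, it suffices to prove $\mathcal A\ge\mu|S|^2$ for some $\mu>9\gamma^2/(2rB_0)$. This condition on $\mu$ holds if
$$\mu>\frac{2.44\,d}{(d-1)^3}\quad(5\le d\le10),\qquad \mu>0.019\quad(d\ge11). \tag{23}$$

### Lower bound for $\mathcal A$

We have $\eta\ge2\xi wx$, because Lemma 7 gives $\eta\ge0.36\,x$ when $d\ge11$. Also $N\le b|S|^2$. By (7), $\mathcal A\ge\min(\mu_1,\mu_2)|S|^2$, where
$$\mu_1=1-\delta-\xi w^2-(1+x)(\eta-2\xi wx),$$
$$\mu_2=\mu_1+\frac\sigma r(2\vartheta\eta'-4\xi w)-\sigma(\lambda^2-2\vartheta\lambda\eta).$$
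Since $2\vartheta\sigma\lambda<1$, the coefficient of $\eta$ is negative in both expressions. So we may replace $\eta$ by $\bar\eta$ and $\eta'$ by $\eta_1+\eta_2\sigma$.

**The case $5\le d\le10$.** Here $\mu_1\ge m$. Using $1-x\ge\sigma/2$, $r\bar\eta\ge0.45$ and $r\ge10/9$, we get
$$\mu_2\ge m-r^{-2}\sigma\,(\Lambda^2-0.81\Lambda-0.625).$$
If the quadratic is positive, then $\Lambda>1.2$. In that case $\Lambda\le t$ and $\sigma\le4e^{-2\Lambda}$. The function $4e^{-2\Lambda}(\Lambda^2-0.81\Lambda-0.625)$ takes its maximum on $[0,\infty)$ at $\Lambda=1.924\ldots$, where it is less than $0.13$.

So we may take $\mu=m-0.13/r^2$. The following table verifies (23).

| $d$ | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|
| $m-0.13/r^2$ exceeds | 0.196 | 0.145 | 0.108 | 0.080 | 0.057 | 0.039 |
| $2.44\,d/(d-1)^3$ is below | 0.191 | 0.118 | 0.080 | 0.057 | 0.043 | 0.034 |

**The case $d\ge11$.** Here $1-\delta=2\bar\eta$, $\bar\eta\ge0.433$ and $1.9\,r\bar\eta\ge0.9$. Both $\mu_1$ and $\mu_2$ are concave in $w\in[1,2]$, so it suffices to check the two endpoints.

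* At $w=1$ we have $\mu_1\ge0.353-0.273x+0.16x^2\ge0.236$. The middle term of $\mu_2$ is nonnegative.
* At $w=2$ we have $\mu_1\ge0.113-0.113x+0.32x^2$. The middle term of $\mu_2$ is at least $\sigma(0.361\sigma-0.1935)/r\ge-0.026$.

Thus $\min(\mu_1,\mu_2)\ge\Pi(x)-\mathcal L$, where
$$\Pi(x)=\min\{0.236,\ 0.087-0.113x+0.32x^2\},\qquad \mathcal L=r^{-2}\sigma\Lambda(\Lambda-0.9)_+ .$$
There are three ranges of $\Lambda$.

1. If $\Lambda\le0.9$, then $\mathcal L=0$ and $\Pi\ge0.07$.
2. If $0.9<\Lambda\le1.2$, then $t\ge0.9/1.1$, so $x\ge0.67$ and $\Pi\ge0.15$. Also $\mathcal L\le\sigma\lambda^2/4\le0.11$.
3. If $\Lambda>1.2$, then $t\ge\Lambda$, so $x\ge0.833$ and $\Pi\ge0.214$. Also $\mathcal L\le4e^{-2\Lambda}\Lambda(\Lambda-0.9)\le0.183$, the maximum being at $\Lambda=1.622\ldots$

So $\mu=0.03$ is admissible, and (23) holds.

### Conclusion

Inequality (22) now forces $S=0$ and $Z=0$ on $\Omega$. Then $F=0$ by (7), and $V=I\le1$ by (16). Identity (11) becomes
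$$0\le\mathcal E=c_d\big(V-V^{1-2/d}\big)\le0 .$$
Therefore $I=V=1$, and $u$ is an optimizer in (B). Since $u$ is balanced, $u\equiv1$. In particular $\Omega=\mathbb S^d$ and $g=g_0$.

By (5), $\phi$ is a Killing spinor. As in the proof of Proposition 10, $\nabla^2x=-xg_0$, so $x=e\cdot y$ for some $e\in\mathbb R^{d+1}$. Moreover $|e|^2=x^2+|J|^2=1$.

Project stereographically from $e$. Then
$$|\phi_-|^2=a=\frac1{1+|z|^2},\qquad w=(1+|z|^2)^d(1+|z|^q)^{1-d}.$$
Since $S_-=0$, the spinor $(1+|z|^2)^{1/2}\phi_-$ is a twistor spinor on $\mathbb R^d$. Twistor spinors on $\mathbb R^d$ are affine when $d\ge3$. This one has constant length, so it is constant.

In the flat metric, the first component of the solution is therefore
$$\Big(\frac2{1+|z|^2}\Big)^{(d-1)/2}\sqrt w\,\phi_-=(1+|z|^q)^{-(d-1)/2}\psi_0$$
with $\psi_0$ constant. This proves Theorem 3, and with it Theorem 1. ∎

## 7. Proof of Corollary 2

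The operator $\mathrm d+\mathrm d^*$ is the Dirac operator of the Clifford module $\Lambda^*\mathbb C^d$. This module is an orthogonal sum of copies of $\Sigma$, on each of which the operator acts as $\pm D$. Write $\beta=\bigoplus_i\psi_i$. Since $p<2<q$, Minkowski's inequality and Theorem 1 give
$$K_d^2\|\beta\|_q^2\le K_d^2\sum_i\|\psi_i\|_q^2\le\sum_i\|D\psi_i\|_p^2\le\|(\mathrm d+\mathrm d^*)\beta\|_p^2 .$$

Equality holds for the function $f=(1+|z|^q)^{-(d-1)/2}$. It also holds for the exact 1-form $\mathrm dv=f\sum_j z_j\,\mathrm dz_j$. Indeed, $\Delta v=d\,f^{q-1}$, and inversion gives $\int|z|^qf^q=\int f^q$. The Hodge star gives sharpness in degrees $d$ and $d-1$. ∎

## References

[BM] B. Bieganowski, J. Mederski, *Explicit counterexamples to Frank–Loss optimizer conjectures for critical Dirac and vector Sobolev inequalities*, arXiv:2610.15787.

[FL1] R. L. Frank, M. Loss, *Which magnetic fields support a zero mode?*, J. Reine Angew. Math. 788 (2022), 1–36.

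[FL2] R. L. Frank, M. Loss, *Existence of optimizers in a Sobolev inequality for vector fields*, Ars Inveniendi Analytica (2022).

[FL3] R. L. Frank, M. Loss, *A sharp criterion for zero modes of the Dirac equation*, J. Eur. Math. Soc.

[S] J. Seo, *Sharp Dirac–Sobolev inequalities in low dimensions*, arXiv:2611.37607.

[SA] *Sharp Aubin inequalities on $\mathbb S^n$*, arXiv:2610.23069.

[SM] *Sharp Sobolev inequalities under first moment constraints*, arXiv:2610.20001.

[W] G. N. Watson, *A note on gamma functions*, Edinburgh Math. Notes 42 (1959), 7–9.

[WZ1] G. Wang, M. Zhang, *Stability of spinorial Sobolev inequalities on $\mathbb S^n$*, preprint (2025).

[WZ2] G. Wang, M. Zhang, *Another sharp criterion for Dirac zero modes*, arXiv:2609.34958.
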